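\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\bg}{\mathbf g}
\newcommand{\bu}{\mathbf u}
\newcommand{\bF}{\mathbf F}
\newcommand{\bV}{\mathbf V}
\newcommand{\bp}{\mathbf p}
\newcommand{\bn}{\mathbf n}
\newcommand{\sm}{\mathsf m}
\newcommand{\st}{\mathsf t}
\newcommand{\sr}{\mathsf r}
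\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\title[Failure of soliton resolution near ground states]
{NLS with pure and combined nonlinearities on the line: failure of soliton resolution near ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that soliton resolution fails in $H^1(\R)$, arbitrarily close to ground states, for the NLS equation with a focusing power $p>4$, $p\neq5$, and with mass-subcritical defocusing-focusing powers $4<q<p<5$. Orbitally stable ground states are included. The solutions we construct are the sum of a soliton, a free wave, and a third wave of positive mass, which spreads sublinearly and never becomes free. This wave is reflected infinitely many times by the soliton, while the soliton is steered by incoming radiation of arbitrarily small mass. No condition on internal modes, embedded eigenvalues, or the Fermi golden rule is needed.
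\end{abstract}

\maketitle

\section{Introduction}
We study the long-time behavior of the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}
i\partial_t\psi+\partial_x^2\psi+f(\psi)=0\\
\psi(0)=\psi_0\in H^1(\R).
\end{cases}
\end{equation}
The two models we have in mind are the focusing power
\begin{equation}\label{pure}
f(u)=|u|^{p-1}u,
\end{equation}
and its perturbation by a defocusing term of lower order,
\begin{equation}\label{comb}
f(u)=|u|^{p-1}u-|u|^{q-1}u,\qquad q<p.
\end{equation}
On the line, a power is short-range if it is larger than $3$, and mass-subcritical if it is smaller than $5$. Solutions are continuous $H^1$-valued functions satisfying the Duhamel formula for the free group $U(t)=e^{it\partial_x^2}$. They conserve mass, energy, and momentum. For every $\omega>0$ both models have a standing wave $e^{i\omega t}Q_\omega(x)$, where the ground state $Q_\omega$ is the positive even $H^1$ solution to
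\begin{equation}\label{eqQ}
-Q''+\omega Q-f(Q)=0,
\end{equation}
see \cite{BL83}. Translations, phase rotations, and Galilean boosts turn standing waves into solitons.

\subsection{Purpose of the work}
Bellazzini, Forcella, and Georgiev \cite{BFG} proved, in the short-range mass-subcritical regime, that solutions to \eqref{NLS}, \eqref{comb} with finite variance and small mass behave like free waves. Larger masses allow solitons, and the soliton resolution conjecture predicts that solitons are the only obstruction: a bounded global solution should be asymptotic to a free wave plus finitely many solitons, see \cite{Soffer,Tao}. Its first case is the full asymptotic stability of one ground state, see the review \cite{Germain}.

We show that in the energy space this prediction is false, even in the following weak form. We say that $\psi$ \emph{resolves} if there is $\phi\in L^2$ such that, for every $\varepsilon>0$, there are measurable sets $\Omega_t\subset\R$ with
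\begin{equation}\label{resolve}
\sup_{t\geq0}|\Omega_t|<\infty,\qquad
\limsup_{t\to+\infty}\|\psi(t)-U(t)\phi\|_{L^2(\R\setminus\Omega_t)}\leq\varepsilon .
\end{equation}
This holds whenever $\psi(t)-U(t)\phi$ is, up to $o_{L^2}(1)$, a finite sum of translates of elements of a compact subset of $L^2$. So it allows multi-solitons, breathers, and solitons whose parameters wander in a compact set.

\begin{thm}\label{thm1}
Assume one of the following:\\
\textup{(i)} $f$ is given by \eqref{pure} with $p>4$, $p\neq5$, and $\omega>0$;\\
\textup{(ii)} $f$ is given by \eqref{comb} with $4<q<p<5$, and $\omega$ lies outside a certain bounded discrete subset of $(0,\infty)$.

\noindent Then every $H^1$-neighborhood of $Q_\omega$ contains a datum whose solution is global and bounded in $H^1$ for $t\geq0$, and does not resolve.
\end{thm}

\begin{remark}
The ground state is orbitally stable in (i) if $p<5$, and in (ii) if $\omega$ is large. It is known that for \eqref{pure} with $p<5$ a perturbation of $Q_\omega$ may contain further small solitons. Definition \eqref{resolve} allows for this, and Theorem \ref{thm1} describes a different phenomenon. It also occurs for \eqref{comb} and for $p>5$, where there are no solitons of small $H^1$-norm.
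\end{remark}

\begin{remark}
We do not treat $p\leq4$ or $p=5$. We make no claim about data with finite variance, nor about the version of the conjecture which concerns generic data only.
\end{remark}

We recall the known results. For the integrable cubic equation, soliton resolution holds for generic weighted data \cite{BJM}. For non-integrable equations on the line, convergence to a soliton plus a (possibly modified) free wave was proved, under spectral assumptions and for perturbations which are small in weighted spaces, by Buslaev and Perelman \cite{BP}, Buslaev and Sulem \cite{BS}, and Collot and Germain \cite{CG}. Krieger and Schlag \cite{KS} proved it for \eqref{pure} with $p>5$, on a manifold of codimension one in a weighted space. In $H^1(\R)$, Cuccagna \cite{Cu1} treated even solutions, for which the soliton does not move, while Martel \cite{Martel} and Cuccagna and Maeda \cite{CM} obtained convergence on bounded regions. In higher dimensions neither weights nor symmetry are needed. Cuccagna \cite{Cu3} proved full asymptotic stability of moving ground states in $H^1(\R^3)$ under spectral assumptions, and Tao \cite{Tao} proved that every bounded solution of an intercritical NLS in dimension $d\geq5$ resolves. By Theorem \ref{thm1}, Tao's theorem has no analogue on the line.

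The general scattering theory of Liu and Soffer \cite{LS}, and of Soffer and Stewart \cite{SS1,SS2} in dimension one, splits a solution into a free wave and a \emph{weakly localized} part. The latter is allowed to spread sublinearly, and the question is whether it can really do so. For prescribed time-dependent potentials, examples go back to Yafaev \cite{Yafaev}. Our solutions are examples for the autonomous equation \eqref{NLS}. The closest nonlinear constructions we know are due to Chen, Holmer, and Shen \cite{CHS5,CHS3}. They use a sequence of ever weaker radiation packets to change the shape of a stationary state of the energy-critical wave equation, and they report in \cite{CHS3} an unpublished counterexample to fixed-profile resolution for NLS. In \cite{CHS5,CHS3} the non-radiative part stays localized, and its profile does not converge. Here the profile converges, and localization fails.

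Theorem \ref{thm1} follows from a more precise result for general nonlinearities. We assume the following.

\smallskip
\noindent(H1) $f(u)=f_0(|u|)u$ with $f_0$ real and smooth on $(0,\infty)$. There is $q>4$ such that $|f^{(j)}(u)|\leq C_j|u|^{q-j}$ for $0<|u|\leq1$ and all $j\geq0$.

\smallskip
\noindent(H2) For $\omega$ near $\omega_0>0$, equation \eqref{eqQ} has a smooth family of ground states $Q_\omega$, and $\sm(\omega)=\frac12\|Q_\omega\|_{L^2}^2$ satisfies $\sm'(\omega_0)\neq0$.

\smallskip
\noindent(H3) There is no threshold resonance at $\omega_0$. This means that the system $L_+a=\omega_0b$, $L_-b=\omega_0a$ has no bounded solution other than $0$, where
\[
L_+=-\partial_x^2+\omega_0-f_0(Q_{\omega_0})-f_0'(Q_{\omega_0})Q_{\omega_0},\qquad L_-=-\partial_x^2+\omega_0-f_0(Q_{\omega_0}).
\]

\begin{thm}\label{thm2}
Assume \textup{(H1)--(H3)}, and let $m>\varepsilon>0$. There exist a solution $\psi\in C([0,\infty);H^1)$ to \eqref{NLS}, a function $\psi_+\in H^1$, and real functions $\gamma(t)$ and $X(t)=o(t)$ such that
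\[
\sup_{t\geq0}\|\psi(t)-e^{i\gamma(t)}Q_{\omega_0}(\cdot-X(t))\|_{H^1}\leq\sqrt m+\varepsilon,
\]
and such that, writing
\begin{equation}\label{decomp}
\psi(t)=e^{i\gamma(t)}Q_{\omega_0}(\cdot-X(t))+U(t)\psi_++W(t),
\end{equation}
we have as $t\to+\infty$:\\
\textup{(i)} $\|W(t)\|_{L^2}^2\to m_\infty$, with $|m_\infty-m|\leq\varepsilon$;\\
\textup{(ii)} $\|\partial_xW(t)\|_{L^2}\to0$, and $\|W(t)\|_{L^2(|x|\geq at)}\to0$ for every $a>0$.
\end{thm}

The trapped mass can thus be arbitrarily small or arbitrarily large. Hypotheses (H2) and (H3) are verified for our two models in the Appendix.

The mechanism is the following. By (H3), the soliton is an almost perfect mirror for slow waves: at relative frequency $k$ it transmits a fraction $O(k^2)$ of the mass. (The cubic soliton, in contrast, is reflectionless.) A mirror with velocity $2\xi$ changes a frequency $\kappa$ into $2\xi-\kappa$. Consider a free wave whose frequencies fill a band of width $v$. After a long time they are sorted in space, so a mirror which overtakes the wave meets them one at a time. If it accelerates suitably, the reflected band has width at most $v/2$. We repeat this along a very lacunary sequence of times $T_n$, with $v_n=2^{1-n}v_1$. The band shrinks to a point, which prevents scattering, and the losses $O(v_n^2)$ are summable. To accelerate the soliton we push it from behind with a wave whose frequency is independent of $n$. This takes a momentum, and therefore a mass, of order $v_n$, which is summable too.

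In Section \ref{sec:lin} we study the linearized operator. In Section \ref{sec:app} we build an approximate solution for every trajectory of the soliton close to the desired one. In Section \ref{sec:rem} we solve for the remainder backwards in time, as in \cite{MM}, and we select the trajectory by a fixed point argument. We need a remainder smaller than $t^{-1/2}$, because internal modes are then harmless. This is the reason for the condition $q>4$.

\subsection{Notations}
We write $\|\cdot\|_r$ for the norm of $L^r(\R)$, $\la u,v\ra=\Rea\int u\bar v$, $\la y\ra=(1+y^2)^{1/2}$, and $\hat\phi(\kappa)=\int e^{-i\kappa x}\phi(x)dx$. The differentials $f^{(j)}$ are taken over $\R$. Since $f$ is a gradient, the forms $\la f^{(j)}(u)(\cdot,\dots,\cdot),\cdot\ra$ are symmetric. Dots denote time derivatives, and $a\lesssim b$ means $a\leq Cb$. In Sections \ref{sec:lin}--\ref{sec:rem} we assume (H1)--(H3). Decreasing $q$ in (H1) if necessary, we take $q\leq5$, and we set $\delta=(q-4)/30$.

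\section{The linearized problem}\label{sec:lin}

Let $\omega$ be close to $\omega_0$ and $Q=Q_\omega$. The function $Q$ decays exponentially, and $|\partial_y^l\partial_\omega^jQ|\lesssim\la y\ra^jQ$. The $\R$-linear operator
\[
\cL_\omega=-\partial_y^2+\omega-f'(Q)
\]
has one negative eigenvalue, and its kernel is spanned by $Q'$ and $iQ$. We write $\cL_0=\cL_{\omega_0}$ and
\[
Z_1=i\partial_\omega Q/\sm'(\omega),\qquad Z_2=-yQ,\qquad Z_3=-iQ',\qquad Z_4=-Q.
\]
If $\sm'(\omega_0)<0$, then $-i\cL_\omega$ has two simple real eigenvalues $\pm\sigma\neq0$. Their eigenfunctions $Y_\pm$ decay exponentially and depend smoothly on $\omega$. In this case only, we add $Z_5=iY_+$ and $Z_6=iY_-$ to the list.

We use the following classical facts, see \cite{Weinstein,Grillakis,CGNT}. The map $Z\mapsto\cL_\omega(iZ)$ preserves the span of the $Z_j$, and its eigenvalues there are real. The matrix $\la Z_j,iZ_l\ra$ is invertible, and $\la Z_j,iQ\ra$ equals $1$ for $j=1$ and $0$ otherwise. Finally,
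\begin{equation}\label{coer}
\la\cL_\omega w,w\ra\gtrsim\|w\|_{H^1}^2\quad\hbox{on}\quad
\mathcal X_\omega=\{w\in H^1:\ \la w,Z_j\ra=0\hbox{ for all }j\}.
\end{equation}

Write $f'(Q)g=\mathsf ag+\mathsf b\bar g$. For $E,\Phi\in\R$ and $\bg=(g_+,g_-):\R\to\C^2$, set
\[
\bV=\begin{pmatrix}\mathsf a&\mathsf b\\ \mathsf b&\mathsf a\end{pmatrix},\quad
\cH_E=\partial_y^2+\diag(E-\omega,-E-\omega)+\bV,\quad
[\bg]_\Phi=e^{-i\Phi}g_++e^{i\Phi}\overline{g_-}.
\]
Then $(i\partial_t-\cL_\omega)[\bg]_{Et}=[\cH_E\bg]_{Et}$. Hypothesis (H3) says that $\cH_E\bg=0$ has no bounded solution $\bg\neq0$ when $E=\omega=\omega_0$. We call $E$ an \emph{eigenvalue} if, for $\omega=\omega_0$, this equation has a solution $\bg\neq0$ in $L^2$. Such solutions decay exponentially.

Let $\mathcal Z$ be the real span of the functions $[\bg]_0$, where $\bg$ runs over the eigenfunctions with $E>0$. The pairings $\la[\bg]_{Et},Z_j\ra$ oscillate with frequency $E$ and solve a linear system with real eigenvalues, so they vanish. Hence $\mathcal Z\subset\mathcal X_{\omega_0}$, and $\la\cL_0\cdot,\cdot\ra$ is a scalar product on $\mathcal Z$. The linearized flow preserves it, so different eigenvalues give orthogonal subspaces. We fix an orthonormal basis $(\varphi_j)$ of $\mathcal Z$, and we denote by $\mathcal Y$ the set of all the functions $Z_j|_{\omega=\omega_0}$ and $\cL_0\varphi_j$.

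\begin{prop}\label{static}
There are finitely many positive eigenvalues $\lambda_j$, so $\mathcal Z$ has finite dimension. Moreover, let $g\in C(\R;H^1)$ have compact support in time, let $F=(i\partial_t-\cL_0)g$, and let $0<\varpi\in L^2(\R_y)$. Then
\begin{equation}\label{smooth0}
\|\la y\ra^{-2}g\|_{L^2_{t,y}}\lesssim\|\varpi\|_2\|F/\varpi\|_{L^2_{t,y}}+\sum_{Y\in\mathcal Y}\|\la g,Y\ra\|_{L^2_t}.
\end{equation}
\end{prop}
\begin{proof}
Let $u\in H^1$ solve $u''+\lambda u=G\in L^1$ with $\lambda\in\R$. Integrating the first order equations for $u'\pm\sqrt{-\lambda}\,u$ from infinity, we get $\|u'\|_\infty+|\lambda|^{1/2}\|u\|_\infty\leq2\|G\|_1$, and
\begin{equation}\label{tail}
2\int_{|y'|\geq|y|}|G|\geq
\begin{cases}
|u'(y)|+\lambda^{1/2}|u(y)|&\hbox{if }\lambda\geq0,\\
|u'(y)+\operatorname{sgn}(y)|\lambda|^{1/2}u(y)|&\hbox{if }\lambda<0.
\end{cases}
\end{equation}
Take $\omega=\omega_0$, and suppose that $E_l\geq0$, $\bg_l\in H^1$, $\|\la y\ra^{-2}\bg_l\|_2=1$, and $\|\cH_{E_l}\bg_l\|_1\to0$. Since $\bV\bg_l$ is bounded in $L^1$, the sequences $E_l$ and $\|\bg_l'\|_\infty$ are bounded. Along a subsequence, $E_l\to E$ and $\bg_l\to\bg\neq0$, locally in $C^1$ and in $\la y\ra^2L^2$. The limit satisfies $\cH_E\bg=0$ and $|\bg|\lesssim\la y\ra$. Thus $g_-$ decays exponentially, and so does $g_+$ if $E<\omega_0$. If $E\geq\omega_0$, the limit of \eqref{tail} shows that $|g_+'|+(E-\omega_0)^{1/2}|g_+|$ decays exponentially. Then (H3) excludes $E=\omega_0$. In all cases \emph{the limit $\bg$ is an eigenfunction}.

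Suppose there are infinitely many positive eigenvalues, and apply this to their eigenfunctions. For all $\Phi$ we have $[\bg_l]_\Phi\in\mathcal X_{\omega_0}$, and $\la[\bg_l]_\Phi,\cL_0[\bg]_\Phi\ra=0$ if $E_l\neq E$. In the limit, \eqref{coer} gives $\bg=0$, a contradiction.

Next, let $\ell_Y(\bg)=\int(g_+\bar Y+g_-Y)$, so that $\la[\bg]_\Phi,Y\ra=\Rea(e^{-i\Phi}\ell_Y(\bg))$. Uniformly in $E\geq0$ and $\bg\in H^1$,
\[
\|\la y\ra^{-2}\bg\|_2\lesssim\|\cH_E\bg\|_1+\sum_{Y\in\mathcal Y}|\ell_Y(\bg)|.
\]
Otherwise we would obtain an eigenfunction annihilated by all the $\ell_Y$, against \eqref{coer}. The case $E<0$ follows by exchanging the components. We apply this inequality to $\bg=\int e^{iEt}(g,\bar g)dt$, and we get \eqref{smooth0} from the Cauchy--Schwarz inequality and Plancherel's theorem.
\end{proof}

We turn to stationary scattering. Let $\beta$ be a real even Schwartz function with $\int\beta=1$ and $\operatorname{supp}\hat\beta\subset[-\nu,\nu]$. For $|k|>\nu$ we define
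\[
\Pi_k(y)=\int e^{i|k||y-y'|+iky'}\beta(y')dy'.
\]
Up to rapidly decaying terms, $\Pi_k$ equals $e^{iky}$ as $ky\to+\infty$, and $0$ as $ky\to-\infty$. Moreover
\begin{equation}\label{Pi}
(\partial_y^2+k^2)\Pi_k=2i|k|e^{iky}\beta,\qquad\la e^{iky}\beta,\Pi_k\ra=\tfrac12 .
\end{equation}

\begin{lemma}\label{outgoing}
Let $E$ vary in a compact subset of $(0,\infty)\setminus(\{\omega_0\}\cup\{\lambda_j\}_j)$, and let $|\omega-\omega_0|$ and $\nu$ be small enough. For every Schwartz function $\bF$, the equation $\cH_E\bg=-\bF$ has a unique solution of the form
\begin{equation}\label{outform}
\bg=(c_+\Pi_k+c_-\Pi_{-k},0)+\mathbf s,
\end{equation}
where $\mathbf s$ is a Schwartz function, $k^2=E-\omega$, and the first term is absent if $E<\omega$. The quantities $c_\pm$ and $\mathbf s$ depend smoothly on $(E,\omega,\bF)$.
\end{lemma}
\begin{proof}
For $E<\omega$ the operator $\cH_E$ is Fredholm of index $0$ and injective. For $E>\omega$, let $G_E$ be the convolution with
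\[
\diag\Big(\frac{e^{i|k||y|}}{2i|k|},\,-\frac{e^{-\sqrt{E+\omega}\,|y|}}{2\sqrt{E+\omega}}\Big).
\]
We must solve $(1+G_E\bV)\bg=-G_E\bF$. For small $c>0$, the operator $G_E\bV$ is compact on $e^{c|y|}L^2$ and smooth in the parameters. An element of the kernel of $1+G_E\bV$ has the form \eqref{outform}, and its flux $\Ima(\bar\bg\cdot\bg')$ is constant. Comparing the limits at $\pm\infty$, we get $|c_+|^2+|c_-|^2=0$. So the kernel is trivial for $\omega=\omega_0$, hence for $\omega$ nearby.
\end{proof}

Taking $\bF=\bV(e^{iky},0)$, with $k$ of either sign, we obtain a solution to $\cH_{\omega+k^2}\bu_k=0$ of the form
\[
\bu_k=\big(e^{iky}+(\st(k)-1)\Pi_k+\sr(k)\Pi_{-k},\,0\big)+\mathbf s_k .
\]
The constancy of the flux gives $|\st|^2+|\sr|^2=1$. The next lemma shows that slow waves are reflected, and it computes their pressure on the soliton.

\begin{lemma}\label{mirror}
\textup{(i)} For $\omega=\omega_0$ and small $k\neq0$, we have $|\st(k)|\lesssim|k|$.\\
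\textup{(ii)} Let $N_k$ be the mean over $\Phi$ of $\frac12f''(Q)([\bu_k]_\Phi,[\bu_k]_\Phi)$. Then
\[
\la N_k,iQ\ra=0,\qquad\la N_k,Q'\ra=-2k|k||\sr(k)|^2 .
\]
\end{lemma}
\begin{proof}
By symmetry we take $k>0$, and we write $\bu_k=\bu=(u_+,u_-)$.

(i) Let $M_k=\|\la y\ra^{-2}\bu\|_2$. The function $u_+$ satisfies \eqref{tail} up to an error $O(k)$. If $M_k/k\to\infty$ along a sequence $k\to0$, then the proof of Proposition \ref{static} shows that $\bu/M_k$ has a bounded limit $\bg\neq0$, against (H3). Hence $M_k\lesssim k$. We conclude by taking the $L^2(0,1)$-norm in
\[
\st e^{iky}=u_+(y)-\int_y^\infty\frac{\sin k(y-y')}{k}(\bV\bu)_+(y')dy'.
\]

(ii) The symmetry of $f''$ gives $\la N_k,Q'\ra=\frac12\int\bV'\bu\cdot\bar\bu$. The integrand is the derivative of $|\bu'|^2+k^2|u_+|^2-(2\omega+k^2)|u_-|^2+\bV\bu\cdot\bar\bu$. This tends to $2k^2|\st|^2$ at $+\infty$ and to $2k^2(1+|\sr|^2)$ at $-\infty$, whence the second identity. Differentiating $f'(u)(iu)=if(u)$, we find $\frac12\la f''(Q)(g,g),iQ\ra=-\la f'(Q)g,ig\ra$. So $\la N_k,iQ\ra$ is a multiple of
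$\int\mathsf b\Ima(\bar u_-u_+)=-\int(\Ima\bar u_-u_-')'=0$.
\end{proof}

We now fix a frequency $k_*>0$ so small that $10k_*^2<\omega_0$, that $|\st(k)|\leq\frac12$ for $0<|k|\leq2k_*$ and $\omega=\omega_0$, and that
\begin{equation}\label{kstar}
|E-j\omega_0|\notin(0,5k_*^2]\quad\hbox{for }j=0,1,2,3\hbox{ and all }E\in\mathfrak E:=\{0,\omega_0,\lambda_i,|\lambda_i\pm\lambda_l|\}_{i,l}.
\end{equation}
We also fix $c>0$ such that $Q$, $Z_j$, $\varphi_j$, and their derivatives are $O(e^{-5c|y|})$.

\section{The approximate solution}\label{sec:app}

\subsection{The trajectory and the moving frame}
Choose $0\leq\chi\in C_c^\infty(\frac14,4)$ such that $\Xi(s)=\int_0^s\chi^2$ satisfies
\[
\Xi(s)=3-\tfrac23s^{-2/3}\ \hbox{ near }[1,2^{3/2}],\qquad\int_0^1\Xi=1,\qquad\Xi(4)=\tfrac{11}4 .
\]
This is possible because $1<\frac34\Xi(1)=\frac74$ and $\Xi(2^{3/2})=\frac83<\frac{11}4$. The average $\bar\Xi(s)=s^{-1}\int_0^s\Xi$ is non-decreasing. It belongs to $[1,2]$ exactly for $s\in[1,2^{3/2}]$, and near this interval
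\begin{equation}\label{lens}
\bar\Xi=3-2s^{-2/3},\qquad\Xi=2+\tfrac13\bar\Xi,\qquad2\Xi-\bar\Xi=4-\tfrac13\bar\Xi .
\end{equation}
Let $v_1\leq k_*/1000$ be small in terms of $m$, $\varepsilon$, and $k_*$. We set
\[
v_n=2^{1-n}v_1,\qquad\xi_n=-\tfrac{11}2v_n,\qquad J_n=\xi_n+v_n[1,2],
\]
so that $\xi_{n+1}=\xi_n+\frac{11}4v_n$ and $J_{n+1}=\xi_n+v_n[\frac{13}4,\frac{15}4]$. We fix $\phi_1$ with $\hat\phi_1\in C_c^\infty(J_1)$ and $\|\phi_1\|_2^2=m$, and we let $h_1=U(t)\phi_1$.

We work for $t\geq t_0$. The times $1\ll t_0\ll T_1\ll T_2\ll\cdots$ are chosen one after the other, each of them large in terms of the previous ones. The desired half-velocity of the soliton is
\[
\xi^0(t)=\xi_1+\sum_{n\geq1}v_n\Xi(t/T_n).
\]
It increases to $0$, and it is locally constant outside the intervals $I_n=[T_n/5,5T_n]$.

We describe deviations from this motion by a measurable function $e(t)$, with one real component for each $Z_j$. We call $e$ \emph{admissible} if $|e(t)|\leq t^{-1-2\delta}$. We then define
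\begin{gather*}
\sm(\omega(t))=\sm(\omega_0)-\int_t^\infty e_1,\qquad\xi(t)=\xi^0(t)-\int_t^\infty e_2,\\
\dot X=2\xi+e_3,\quad X(t_0)=2\xi_1t_0,\qquad
\dot\gamma=\xi\dot X-\xi^2+\omega+e_4,\quad\gamma(t_0)=0.
\end{gather*}
From now on $Q$, $Z_j$, $Y_\pm$, $\sigma$, $\st$, $\sr$ are evaluated at $\omega(t)$. If $\sm'(\omega_0)<0$, we let $b=b_+Y_++b_-Y_-$, where $b_\pm$ are the bounded solutions to $\dot b_+=\sigma b_++e_5$, $\dot b_-=-\sigma b_-+e_6$ with $b_-(t_0)=0$ (we take $\sigma>0$). Otherwise $b=0$. Note that
\[
|b_\pm(t)|\lesssim e^*(t):=\int_{t_0}^\infty\la t-t'\ra^{-4}|e(t')|dt'\lesssim t^{-1-2\delta}.
\]

Let $(\cG(t)g)(x)=e^{i(\gamma+\xi y)}g(y)$, where $y=x-X(t)$. For $\psi=\cG g$, the left-hand side of \eqref{NLS} is $\cG\cP(g)$, with
\[
\cP(g)=i\partial_tg+\partial_y^2g-\omega g-\cD g+f(g),\qquad\cD=\dot\xi y+ie_3\partial_y+e_4 .
\]
The linearization of $\cP$ at $Q$ is $\cP'=i\partial_t-\cL_\omega-\cD$. By the definition of the parameters,
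\begin{equation}\label{PQ}
\cP(Q)+\cP'b=e\cdot Z-\dot\xi^0yQ+O_{H^1}(t^{-2}).
\end{equation}

\subsection{Waves emitted by the soliton}
We describe the $n$-th collision, and we write $T=T_n$, $s=t/T$. We assume inductively that we have a wave $h_n$ which equals $U(t)\phi_n$ for $t\geq T/5$. The function $\hat\phi_n$ may depend on $e$. It is supported in $J_n$, and its derivatives are bounded in terms of $t_0,T_1,\dots,T_{n-1}$.

Until Proposition \ref{approx}, constants may depend on $n$ and on $t_0,T_1,\dots,T_{n-1}$. They do not depend on the admissible $e$, on $T$, or on the later times. We write $o(1)$ for quantities which tend to zero as $T\to\infty$, with the same uniformity. A function of $y$ is $O(a)$ if it is bounded, together with its first derivative, by $Ca\la y\ra^C$.

For $t\in I_n$ we have $\omega=\omega_0+o(1)$, $\xi=\xi_n+v_n\Xi(s)+o(1)$, and $X/2t=\xi_n+v_n\bar\Xi(s)+o(1)$. Hence $\bp=(s,X/T,\xi,\omega)$ stays near a fixed curve, and
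\begin{equation}\label{pdot}
\dot\bp=T^{-1}(1,2\xi,v_n\Xi'(s),0)+O(|e|).
\end{equation}
A \emph{symbol} is a smooth function of $\bp$ near this curve, which has bounded derivatives and vanishes for $s\notin[\frac14,4]$. A symbol depending also on $y$ is \emph{localized} if it takes values in the Schwartz class, and \emph{tempered} if all its derivatives have polynomial growth.

Two waves reach the soliton. Their frequencies and phases are
\[
\kappa_1=\frac X{2t},\qquad\kappa_2=k_*\Big(1-\frac s{100}\Big),\qquad k_j=\kappa_j-\xi,\qquad E_j=\omega+k_j^2,
\]
\[
\Phi_1=\gamma-\frac{X^2}{4t},\qquad\Phi_2=\int_T^tE_2,\qquad\hbox{so that}\quad\dot\Phi_j=E_j+O(|e|).
\]
We have $|k_1|\leq3v_n$ and $0.9k_*\leq k_2\leq1.1k_*$. By \eqref{lens}, the set $I_n'=\{t\in I_n:\kappa_1\in J_n\}$ is an interval, on which
\begin{equation}\label{geom}
k_1\leq-\tfrac12v_n,\qquad2\xi-\kappa_1\in\xi_n+v_n\big[\tfrac{10}3,\tfrac{11}3\big]+o(1).
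\end{equation}

Consider a harmonic $\bn=(n_1,n_2)\in\mathbb Z^2$ with $0<|n_1|+|n_2|\leq3$. We set $\Phi=n_1\Phi_1+n_2\Phi_2$ and $E=n_1E_1+n_2E_2$. Its \emph{active interval} is $I_n'$ if $n_2=0$, and $[T/4,4T]$ otherwise. Symbols attached to a harmonic with $n_2=0$ are always required to vanish for $\kappa_1\notin J_n$. On the active interval, $1\lesssim|n_1k_1^2+n_2k_2^2|\leq4k_*^2$. So \eqref{kstar} gives
\begin{equation}\label{nonres}
\operatorname{dist}(|E|,\mathfrak E)\gtrsim1 .
\end{equation}

Suppose that $E>\omega$, and let $k=\pm\sqrt{E-\omega}$ and $\kappa=\xi+k$. Either $\bn=(1,0)$ and $k=\pm k_1$, or $|k|\geq k_*/2$. Set $t^\sharp=T_{n+1}/4$ if $k=-k_1$, and $t^\sharp=\infty$ otherwise. By \eqref{geom} and the monotonicity of $\xi^0$, for $t'$ in the active interval,
\begin{equation}\label{trans}
|\kappa(t')-\xi(t'')|\geq v_n/4\qquad\hbox{for }t'\leq t''\leq t^\sharp .
\end{equation}
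In the four cases $(\Phi,k)=(\Phi_j,\pm k_j)$ the rays leaving the soliton diverge, in the sense that
\begin{equation}\label{diverge}
-k\dot\kappa\gtrsim T^{-1}\quad\hbox{on the active interval.}
\end{equation}
Indeed, for $k=k_1,-k_1,k_2,-k_2$, the quantity $T\dot\kappa$ equals, up to $o(1)$ and in this order, $v_n\bar\Xi'$, $-\frac13v_n\bar\Xi'$, $-k_*/100$, and $2v_n\Xi'+k_*/100$.

We fix $\beta$ as in Section \ref{sec:lin}, with $\nu\leq v_n/100$ small in terms of $v_n$, $k_*$, and $\Xi$. For a symbol $a(\bp)$ we define the \emph{emitted wave}
\[
\cW[a,\Phi,k](t)=\int_{-\infty}^tU(t-t')G(t')dt',\qquad G=2|k|a\,\cG\big(e^{-i\Phi+iky}\beta\big).
\]
Its Fourier transform is supported within distance $\nu$ of the values taken by $\kappa$ on the active interval.

\begin{lemma}\label{emit}
The wave $h=\cW[a,\Phi,k]$ has the following properties.\\
\textup{(i)} There is a tempered symbol $F$, supported in the support of $a$, such that
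\[
\cG^{-1}h=e^{-i\Phi}\big(a\Pi_k+T^{-1}F\big)+O(T^{-2}+e^*)\quad\hbox{on }I_n.
\]
For $5T\leq t\leq t^\sharp$ we have $\cG^{-1}h=O(t^{-3})$.\\
\textup{(ii)} $\|h(t)\|_2^2=\int_{-\infty}^t2|k||a|^2dt'+O(1)$.\\
\textup{(iii)} $\|h(t)\|_{W^{1,\infty}}\lesssim Tt^{-1/2}$. If $(\Phi,k)=(\Phi_j,\pm k_j)$, then
\[
\|h(t)\|_{W^{1,\infty}}\lesssim(1+t/T)^{-1/2}\log T .
\]
\textup{(iv)} If $(\Phi,k)=(\Phi_2,k_2)$, the free wave $\int_\R U(t-t')G(t')dt'$ satisfies the last bound for all $t\geq t_0$. It satisfies \textup{(i)} with $e^{iky}$ in place of $\Pi_k$, and its image under $\cG^{-1}$ is $O(T^{-3})$ for $t\leq T/5$.
\end{lemma}
\begin{proof}
(i) Let $\Theta=\gamma-\Phi$, so that $\dot\Theta=2\xi\kappa-\kappa^2+O(|e|)$. Put $\tau=t-t'$ and $D=X(t)-X(t')$. In this paragraph a prime on $a,k,\kappa,\Theta$ denotes the value at time $t'$. By Galilean invariance, $e^{i\Phi(t)}\cG(t)^{-1}U(\tau)G(t')$ equals
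\begin{equation}\label{kernel}
2|k'|a'\,e^{i[\Theta'-\Theta+(\kappa'-\xi)y+\kappa'D-\kappa'^2\tau]}\,(U(\tau)\beta)(y+D-2\kappa'\tau).
\end{equation}
The function $(U(\tau)\beta)(z)$ and its derivatives are bounded, and they decay rapidly in $z$ in the region $|z|\geq3\nu|\tau|$. By \eqref{trans}, $|D-2\kappa'\tau|\geq v_n|\tau|/2$. Therefore \eqref{kernel} and its $y$-derivative are bounded by $C_N\la y\ra^N\la\tau\ra^{-N}$, for every $N$. This proves the claim for $t\geq5T$, and on $I_n$ it allows us to keep only $\tau\leq T^{1/4}$.

In that range we expand $a'$, $k'$, $\kappa'$, $D$, and $\Theta'-\Theta$ by \eqref{pdot}. The leading terms are $a$, $k$, $\kappa$, $2\xi\tau$, and $(\kappa^2-2\xi\kappa)\tau$. The next ones are $T^{-1}$ times polynomials in $\tau$ with coefficients smooth in $\bp(t)$. The errors are bounded by $C\la\tau\ra^C(T^{-2}+e^*)$. We insert these expansions in \eqref{kernel} and use Taylor's formula, noting that the argument of $U(\tau)\beta$ remains $y-2k\tau+O(1)$. The term of order $T^{-1}$ defines $F$, and the leading term is
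\[
2|k|a\int_0^\infty e^{ik^2\tau}U(\tau)(e^{iky}\beta)\,d\tau=a\Pi_k .
\]

(ii) By (i) and \eqref{Pi}, $\frac d{dt}\|h\|_2^2=2\la G,h\ra=2|k||a|^2+O(T^{-1})$ on $I_n$.

(iii) The frequencies are bounded, so it suffices to estimate $\|h\|_\infty$. The first bound follows from $\|U(\tau)G\|_\infty\lesssim\la\tau\ra^{-1/2}$. For the second, fix $(t,x)$ and evaluate all parameters at $t'$. With $d=\frac{x-X}{2\tau}-\kappa$,
\[
U(\tau)G(t')(x)=\frac{2|k|a}{(4\pi i\tau)^{1/2}}\,e^{i\Theta+i\frac{(x-X)^2}{4\tau}}\int e^{-idy+\frac{iy^2}{4\tau}}\beta(y)dy .
\]
The last integral is a smooth function of $(d,1/\tau)$ with bounded derivatives, and it is $O(|\tau|^{-N})$ for $|d|\geq2\nu$. So the times with $|\tau|\leq1$ or $|d|\geq2\nu$ give an acceptable contribution. At the other times, the $t'$-derivative of the phase is $d(d+2k)+O(|e|)$, and
\[
\dot d=\frac{k+d+O(|e|)}\tau-\dot\kappa .
\]
By \eqref{diverge}, $\dot d$ has the sign of $k$ and $|\dot d|\gtrsim\tau^{-1}+T^{-1}$. In particular these times form an interval. Since $|\dot k|\lesssim T^{-1}$ and $\nu$ is small, the derivative of $d(d+2k)$ has a constant sign and the same lower bound. The $O(|e|)$ part of the phase contributes a factor of bounded variation. Van der Corput's lemma bounds the integral over $\tau\sim\tau_0$ by $C\tau_0^{-1/2}\min(\tau_0,T)^{1/2}$, and we sum over the dyadic values of $\tau_0$.

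(iv) We must add the range $-4T\leq\tau<0$. There \eqref{trans} holds also for $t''\leq t'$, and $|\dot\kappa_2|\leq k_2/(10|\tau|)$. So $\dot d$ is negative and of size $|\tau|^{-1}$, and the same proofs apply. The leading term is now $a\int2\cos(k(y-y'))e^{iky'}\beta(y')dy'=ae^{iky}$.
\end{proof}

Emitted waves allow us to remove oscillating sources. Let $\bF$ be a localized symbol attached to a harmonic with $E>0$. By \eqref{nonres} and Lemma \ref{outgoing}, we can solve $\cH_E\bg=-\bF$ in the form \eqref{outform}. We set
\[
\Gamma(\bF,\Phi)=\cG^{-1}\big(\cW[c_+,\Phi,k]+\cW[c_-,\Phi,-k]\big)+[\mathbf s]_\Phi .
\]

\begin{lemma}\label{correct}
There is a localized symbol $\tilde\bF$, attached to the same harmonic, such that $\Gamma=\Gamma(\bF,\Phi)$ satisfies on $I_n$
\[
\Gamma=[\bg]_\Phi+O(T^{-1}),\qquad
\cP'\Gamma+[\bF]_\Phi=T^{-1}[\tilde\bF]_\Phi+O_{H^1}(T^{-2}+|e|+e^*).
\]
\end{lemma}
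\begin{proof}
The first identity is Lemma \ref{emit}(i). For the second, write $\cP'=\cG^{-1}(i\partial_t+\partial_x^2)\cG+f'(Q)$. By \eqref{Pi}, the first operator maps $\cG^{-1}\cW[c_\pm,\Phi,\pm k]$ exactly to $e^{-i\Phi}c_\pm(\partial_y^2+k^2)\Pi_{\pm k}$. The action of $f'(Q)$ on these waves is given by Lemma \ref{emit}(i). By \eqref{pdot}, $\cP'[\mathbf s]_\Phi=[\cH_E\mathbf s+T^{-1}\tilde{\mathbf s}]_\Phi+O_{H^1}(|e|)$, with a localized symbol $\tilde{\mathbf s}$. The leading terms add up to $[\cH_E\bg]_\Phi=-[\bF]_\Phi$.
\end{proof}

\subsection{The collisions}
The explicit kernel of $U(t)$ gives, on $I_n$,
\begin{equation}\label{hn}
\cG^{-1}h_n=T^{-1/2}e^{-i\Phi_1}\big(A_1e^{ik_1y}+T^{-1}F+O(T^{-2})\big),\qquad A_1=\frac{\hat\phi_n(\kappa_1)}{(4\pi is)^{1/2}},
\end{equation}
where $F$ is a tempered symbol vanishing for $\kappa_1\notin J_n$. For $t\geq5T$ we have $\operatorname{dist}(X/2t,J_n)\geq v_n/5$, so $\cG^{-1}h_n=O(t^{-3})$ by non-stationary phase. For the same reason $\cG^{-1}h_1=O(t^{-3})$ on $[t_0,T_1/5]$, uniformly for large $t_0$.

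We define the amplitude $A_2\geq0$ of the pushing wave by Newton's law,
\begin{equation}\label{newton}
2k_2^2|\sr(k_2)|^2A_2^2=\sm(\omega)v_n\chi(s)^2+2k_1^2|\sr(k_1)|^2|A_1|^2 .
\end{equation}
Since $\chi>0$ near the support of $A_1$, the function $A_2$ is a symbol. Let $H_n$ be $T^{-1/2}$ times the free wave in Lemma \ref{emit}(iv), with $a=A_2$. We now cancel the terms of size $T^{-1/2}$, $T^{-1}$, and $T^{-3/2}$ in
\begin{equation}\label{cubic}
\cP'\eta+\tfrac12f''(Q)(\eta,\eta)+\tfrac16f'''(Q)(\eta,\eta,\eta)-T^{-1}v_n\chi^2yQ .
\end{equation}

\emph{First order.} Let $\bF_j=A_j\bV(e^{ik_jy},0)$ and
\[
\eta_1=\cG^{-1}(h_n+H_n)+T^{-1/2}\big(\Gamma(\bF_1,\Phi_1)+\Gamma(\bF_2,\Phi_2)\big).
\]
By \eqref{hn} and Lemmas \ref{emit} and \ref{correct},
\[
\eta_1=T^{-1/2}g_n+O(T^{-3/2}),\qquad g_n:=[A_1\bu_{k_1}]_{\Phi_1}+[A_2\bu_{k_2}]_{\Phi_2},
\]
and $\cP'\eta_1=T^{-3/2}S+T^{-1/2}O_{H^1}(T^{-2}+|e|+e^*)$. Here $S$ is a sum of two terms $[\tilde\bF_j]_{\Phi_j}$ with localized symbols $\tilde\bF_j$.

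\emph{Second order.} The coefficient of $T^{-1}$ in \eqref{cubic} is $\frac12f''(Q)(g_n,g_n)-v_n\chi^2yQ$. It is a trigonometric polynomial of degree two in $(\Phi_1,\Phi_2)$, with mean
\[
M=|A_1|^2N_{k_1}+A_2^2N_{k_2}-v_n\chi^2yQ .
\]
Since $\la yQ,Q'\ra=-\sm(\omega)$, Lemma \ref{mirror} and \eqref{newton} show that $M$ is orthogonal to $\ker\cL_\omega$. Hence $\cL_\omega^{-1}M$, chosen orthogonal to the kernel, is a localized symbol. The rest of the polynomial is a sum of terms $[\bF]_\Phi$ with $E>0$. We let $T\eta_2$ be the sum of $\cL_\omega^{-1}M$ and of the corresponding $\Gamma(\bF,\Phi)$. Then $\eta_2=T^{-1}\tilde g_n+O(T^{-2})$, where $\tilde g_n$ has tempered coefficients and contains only harmonics with $|n_1|+|n_2|\in\{0,2\}$.

\emph{Third order.} The coefficient of $T^{-3/2}$ is $S+f''(Q)(g_n,\tilde g_n)+\frac16f'''(Q)(g_n,g_n,g_n)$. It contains only harmonics with $|n_1|+|n_2|\in\{1,3\}$, so its mean is zero. We let $T^{3/2}\eta_3$ be the sum of the corresponding $\Gamma(\bF,\Phi)$.

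At each order the coefficients with $n_1\neq0$ vanish for $\kappa_1\notin J_n$, as required. For $\eta=\eta_1+\eta_2+\eta_3$ and $t\in I_n$, we conclude that
\begin{equation}\label{res3}
\hbox{the $H^1$-norm of \eqref{cubic} is }\lesssim T^{-2}+T^{-1/2}(|e|+e^*).
\end{equation}

Let $h_{n+1}$ be the sum of the emitted waves with $k=-k_1$ which appear in $\cG\eta_1$ and $\cG\eta_3$, including their powers of $T$. For $t\geq4T$ it equals $U(t)\phi_{n+1}$. By \eqref{geom}, $\hat\phi_{n+1}$ is supported in $J_{n+1}$. By the definition of $\cW$, its derivatives are bounded in terms of $t_0,T_1,\dots,T_n$. This closes the induction.

Denote by $\eta^{(n)}=\eta_1+\eta_2+\eta_3-\cG^{-1}h_n$ the terms which are new at step $n$. They are defined for all $t\geq t_0$. Our approximate solution is
\[
\Psi[e]=\cG(Q+\eta),\qquad\eta=b+\cG^{-1}h_1+\sum_{n\geq1}\eta^{(n)} .
\]
From now on, $C$ and the implicit constants are independent of $n$, $t_0$, and all the $T_j$. Constants which may depend on $n,t_0,T_1,\dots,T_{n-1}$ are denoted by $C_n$.

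\begin{prop}\label{approx}
Let $v_1$ be small, $t_0$ large, and each $T_n$ large in terms of the previous choices. For every admissible $e$, the function $\eta$ and the residual $\cR=\cP(Q+\eta)-e\cdot Z$ satisfy
\begin{gather}
\|\cG\eta\|_{H^1}\leq\sqrt m+\varepsilon/2,\qquad\|\eta\|_{W^{1,\infty}}\lesssim t^{-1/2+\delta},\label{a1}\\
\Big\|e^{-c|y|}\Big(\eta-\sum_nT_n^{-1/2}g_n\Big)\Big\|_{W^{1,\infty}}\leq Ct^{-1-2\delta}+\sum_nC_nT_n^{-1}\mathbf 1_{I_n},\label{a2}\\
\|\cR\|_{H^1}\leq Ct^{-3/2-8\delta}+\sum_nC_nT_n^{-1/2}(|e|+e^*)\mathbf 1_{I_n}.\label{a3}
\end{gather}
Moreover, $\Psi[e]$ has a decomposition \eqref{decomp} with the properties \textup{(i)} and \textup{(ii)} of Theorem \ref{thm2}.
\end{prop}
\begin{proof}
We begin with the masses. We take $T=T_n$ so large that every $o(1)$ coming from step $n$ is at most $v_n^2$. Let $m_n=\|\phi_n\|_2^2$. Since $\dot\kappa_1=(|k_1|+o(1))/t$ on $I_n'$, Plancherel's theorem gives $T^{-1}\int2|k_1||A_1|^2dt=m_n+o(1)$. Set
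\[
B_n(t)=T^{-1}\int_{-\infty}^t2|k_1||\sr(k_1)|^2|A_1|^2dt'.
\]
By Lemma \ref{mirror}(i), $B_n(\infty)=m_n(1-O(v_n^2))+o(1)$. Let $h_n^{\st}=T^{-1/2}\cW[(\st(k_1)-1)A_1,\Phi_1,k_1]$. Then
\[
\|h_{n+1}(t)\|_2^2=B_n(t)+o(1),\qquad\|h_n(t)+h_n^{\st}(t)\|_2^2=m_n-B_n(t)+o(1)\qquad(t\geq T/5).
\]
The first identity is Lemma \ref{emit}(ii). The second follows from the same computation, using \eqref{hn} and $2\Rea(\st-1)+|\st-1|^2=-|\sr|^2$. Hence $m_n$ converges to a limit $m_\infty$, and $|m_n-m|\lesssim(1+m)v_1^2$.

After the collision, the free wave $h_n+h_n^{\st}$ has mass $O((1+m)v_n^2)$. By \eqref{newton} and Lemma \ref{emit}(ii), $H_n$ and the two first order waves emitted with $k=\pm k_2$ have mass $O((1+m)v_n/k_*)$. The higher order waves and the localized terms are $o(1)$ in $H^1$. All the waves have frequencies in a fixed compact set.

Each wave listed in the last paragraph equals, for $t\geq4T_n$, the free evolution of some function. Let $\psi_+$ be the sum of these functions over all $n$, leaving out the third order part of $h_{n+1}$. The sum converges in $H^1$, because $\sum v_n^{1/2}<\infty$. For $T_n/5\leq t<T_{n+1}/5$ set $W_0=h_n+h_n^{\st}+h_{n+1}$, and set $W_0=h_1$ for $t<T_1/5$. Then
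\[
\|\cG\eta-W_0\|_{H^1}\lesssim((1+m)v_1/k_*)^{1/2}+t_0^{-1},\qquad\lim_{t\to\infty}\|\cG\eta-W_0-U(t)\psi_+\|_{H^1}=0 .
\]
The Fourier supports of $h_n+h_n^{\st}$ and $h_{n+1}$ are disjoint subsets of $[-6v_n,0]$. So $\|W_0\|_2^2=m_n+o(1)$ and $\|\partial_xW_0\|_2\leq6v_n\|W_0\|_2$. By \eqref{kernel} and non-stationary phase, the mass of $W_0$ in $|x|\geq20v_nt$ is $o(1)$. Since $\xi\to0$ and $\omega\to\omega_0$, we obtain the decomposition of $\Psi[e]$ and the first bound in \eqref{a1}.

By Lemma \ref{emit}(iii) and (iv), $\|\eta^{(n)}\|_{W^{1,\infty}}\leq C_n(t+T_n)^{-1/2}\log T_n\leq2^{-n}t^{-1/2+\delta}$. Here the first order waves use the second bound in (iii), and the other waves use the first. This proves \eqref{a1}.

For $t\in I_n$ consider the waves which do not take part in the $n$-th collision, and for $t\notin\bigcup I_n$ consider all the waves. By Lemma \ref{emit} and the comment after \eqref{hn}, their sum in the moving frame is at most $Ct^{-2}e^{c|y|}$, together with its derivative. Indeed, the constant of step $j$ is absorbed by a factor $T_j^{-1}$. This gives \eqref{a2}.

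Finally, let $\cR_4$ be the remainder in the third order Taylor expansion of $f(Q+\eta)$ at $Q$. Distinguishing the cases $|\eta|\leq Q/2$ and $|\eta|>Q/2$, and using $|Q'|\lesssim Q$, we get
\[
|\cR_4|+|\partial_y\cR_4|\lesssim(Q+|\eta|)^{q-4}|\eta|^3(|\eta|+|\partial_y\eta|).
\]
Thus $\|\cR_4\|_{H^1}\lesssim\|\eta\|_{W^{1,\infty}}^4+\|\eta\|_\infty^{q-1}\lesssim t^{-3/2-8\delta}$, by the choice of $\delta$. Together with \eqref{PQ}, \eqref{res3}, and $|b_\pm|\lesssim e^*$, this proves \eqref{a3}.
\end{proof}

\section{Control of the remainder}\label{sec:rem}

Let $\mu\in(0,1)$ be a small constant and $K$ a large one, both to be fixed below. After them we choose $t_0$, and then $\Lambda_1,T_1,\Lambda_2,T_2,\dots$, in this order. We require $\Lambda_n\geq KC_n$ for all the constants $C_n\geq1$ which appear at step $n$. This is not circular, because $C_n$ is uniform over admissible $e$ and does not depend on $T_n$. Define
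\[
\theta(t)=t^{-1/2-\delta}+\sum_n\Lambda_nT_n^{-1/2}\mathbf 1_{[T_n/10,10T_n]}(t),\qquad
\rho(t)=t^{-1/2-4\delta}\exp\Big(-\mu^{-2}\int_{t_0}^t\theta^2\Big).
\]
For $t_0$ and $T_n$ large,
\[
\theta\leq t^{-1/2+\delta},\qquad\rho\geq t^{-1/2-5\delta},\qquad K\rho\leq\theta,\qquad\int_t^\infty\theta^2\rho\leq\rho(t).
\]
We work in the set
\[
\mathcal K=\Big\{e:\ |e|\leq K\theta\rho\ \hbox{ a.e.},\quad\Big|\int_t^\infty e_1\Big|\leq K\rho(t)\ \hbox{ for all }t\geq t_0\Big\}.
\]
It is convex and weakly-$*$ compact in $L^\infty$, and its elements are admissible. For $t\in I_n$, the function $\theta\rho$ varies by a bounded factor on $|t'-t|\leq T_n^{9/10}$, so $e^*\lesssim K\theta\rho$ on $I_n$. Proposition \ref{approx} then gives, for $e\in\mathcal K$,
\begin{equation}\label{bounds}
\begin{gathered}
|\omega-\omega_0|+\|e^{-c|y|}\eta\|_{W^{1,\infty}}\lesssim\theta,\qquad\|\cR\|_{H^1}\lesssim\theta^2\rho,\\
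|e|+|\dot\xi|+\|\eta\|_{W^{1,\infty}}^{q-1}+\Big\|e^{-c|y|}\Big(\eta-\sum_nT_n^{-1/2}g_n\Big)\Big\|_{W^{1,\infty}}\lesssim\theta^2 .
\end{gathered}
\end{equation}
\emph{In this section the implicit constants do not depend on $\mu$, $K$, $t_0$, $\Lambda_n$, or $T_n$.}

Fix $e\in\mathcal K$ and $T_*>t_0$. We solve, backwards from $w(T_*)=0$,
\begin{equation}\label{forced}
\cP(Q+\eta+w)=(e-\tilde e)\cdot Z,\qquad w(t)\in\mathcal X_{\omega(t)},
\end{equation}
where $\tilde e$ is a Lagrange multiplier. With $\cN=f(Q+\eta+w)-f(Q+\eta)-f'(Q)w$, the equation reads
\begin{equation}\label{eqw}
i\partial_tw=\cL_\omega w+\cD w-\cN-\cR-\tilde e\cdot Z .
\end{equation}
The constraint is equivalent to
\begin{equation}\label{mult}
\la\tilde e\cdot Z,iZ_j\ra=\la\cL_\omega w+\cD w-\cN-\cR,iZ_j\ra+\dot\omega\la w,\partial_\omega Z_j\ra\quad\hbox{for all }j.
\end{equation}
This determines $\tilde e$ as a locally Lipschitz function of $w\in H^1$. So $\cG w$ solves a Schr\"odinger equation with a nonlinearity which is Lipschitz on bounded subsets of $H^1$. There is a unique solution, and it continues as long as it remains bounded.

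Suppose that $\|w\|_{H^1}\leq\rho$ on an interval $I$, and set $\bar\rho=\sup_I\rho$. We write
\[
\cN=f''(Q)(\eta,w)+\tfrac12f''(Q)(w,w)+\cN_3 .
\]
With $u=|\eta|+|\partial_y\eta|+|w|$, hypothesis (H1) gives $|\cN_3|+|\partial_y\cN_3|\lesssim(Q+u)^{q-3}u^2(|w|+|\partial_yw|)$. In \eqref{mult} we have $\la\cL_\omega w,iZ_j\ra=0$. By \eqref{bounds}, therefore,
\begin{equation}\label{N3}
\|\cN_3\|_{H^1}\lesssim\theta^2\rho,\qquad|\tilde e|\lesssim\theta\rho .
\end{equation}

The projection $Pw=\sum\la w,\cL_0\varphi_j\ra\varphi_j$ onto $\mathcal Z$ commutes with $i\cL_0$. We split $w=z+r$ with $z=Pw$. From \eqref{eqw} and \eqref{N3},
\begin{gather}
\dot z=-i\cL_0z+O(\theta\rho)\quad\hbox{in }\mathcal Z,\qquad|\la r,Y\ra|\lesssim\theta\rho\quad\hbox{for }Y\in\mathcal Y,\label{eqz}\\
i\partial_tr=\cL_0r+(\cD+\omega-\omega_0)r+F_1+F_2,\quad\|e^{2c|y|}F_1\|_2\lesssim\theta\rho,\quad\|F_2\|_2\lesssim\theta^2\rho.\label{eqr}
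\end{gather}
Here $F_2=-\cN_3-\cR$, and $F_1$ collects the localized terms.

The identities in the next two proofs are justified by regularizing the linear Schr\"odinger equation satisfied by $\cG r$ or $\cG w$. The first proof uses a virial estimate in the form of Kowalczyk, Martel, and Mu\~noz \cite{KMM}. The idea of combining it with a smoothing estimate for a truncation of $r$ is due to Cuccagna and Maeda \cite{CM}.

\begin{lemma}\label{smoothing}
If $\int_I\theta^2\leq1$, then $\int_I\big(\|e^{-c|y|}r\|_2^2+\|e^{-c|y|}\partial_yr\|_2^2\big)dt\lesssim\bar\rho^2$.
\end{lemma}
\begin{proof}
Let $R\geq4/c$ be large, $\zeta=e^{-\la y\ra/R}$, $g=\zeta r$, and $\phi(y)=\int_0^y\zeta^2$. Denote by $M_0$ and $M_1$ the norms of $e^{-c|y|}r$ and $g'$ in $L^2(I\times\R)$. Uniformly in $R$,
\begin{equation}\label{hardy}
\|\la y\ra^{-1/2}g\|_\infty+\|e^{-c|y|}r'\|_2\lesssim\|g'\|_2+\|e^{-c|y|}r\|_2 .
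\end{equation}
Writing \eqref{eqr} as $i\partial_tr=-r''+F$, we have
\[
\frac d{dt}\Ima\int\phi\bar rr'=2\|g'\|_2^2-R^{-1}\int\la y\ra^{-3}|g|^2+\la F,2\phi r'+\phi'r\ra .
\]
We estimate the last term. Real constant multiples of $r$ contribute nothing. After an integration by parts, the potential contributes $O(\|e^{-c|y|}r\|_2^2)$. The term $\dot\xi yr$ contributes $-\dot\xi\int\phi|r|^2$, which is $O(R\theta^2\rho^2)$, and the same bound holds for $ie_3r'$ and $F_2$. For $F_1$ we use \eqref{hardy}. Integrating over $I$, we get
\[
M_1^2\lesssim R\bar\rho^2+M_0^2+R^{-1}M_1^2+\bar\rho(M_0+M_1),\qquad\hbox{hence}\qquad M_1\lesssim R^{1/2}\bar\rho+M_0 .
\]

We may assume $|I|\geq2$. Let $\vartheta(t)$ be a cutoff supported in $I$, with $|\dot\vartheta|\lesssim1$, and equal to $1$ except on two intervals of length one. We apply \eqref{smooth0} to $\vartheta\zeta^2r$ with $\varpi=\zeta^{1/2}$, so that $\|\varpi\|_2\lesssim R^{1/2}$. The commutator satisfies
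\[
|[\partial_y^2,\zeta^2]r|\lesssim\zeta\big(R^{-1}|g'|+R^{-2}|g|+R^{-1}\la y\ra^{-3}|g|\big).
\]
By \eqref{hardy}, it contributes $O(R^{-1/2}(M_0+M_1))$. The other terms of \eqref{eqr}, and the term with $\dot\vartheta$, contribute at most $C(R)\bar\rho$. Also $\la\zeta^2r,Y\ra=\la r,Y\ra+O(R^{-1}\|e^{-c|y|}r\|_2)$. Since $e^{-c|y|}\lesssim\la y\ra^{-2}\zeta^2$, we obtain
\[
M_0\leq C(R)\bar\rho+CR^{-1/2}(M_0+M_1).
\]
We fix $R$ large, and we conclude by \eqref{hardy}.
\end{proof}

We introduce the modified energy
\[
\cE(t)=\tfrac12\la\cL_\omega w,w\ra-\tfrac16\la f''(Q)(w,w),w\ra .
\]
By \eqref{coer}, it is comparable to $\|w\|_{H^1}^2$ on $I$.

\begin{lemma}\label{energy}
If $I=[t_1,t_2]$ and $\int_I\theta^2\leq\mu^2$, then $|\cE(t_1)-\cE(t_2)|\lesssim\mu\bar\rho^2$.
\end{lemma}
\begin{proof}
Let $\nabla\cE=\cL_\omega w-\frac12f''(Q)(w,w)$. Equation \eqref{eqw} becomes
\[
\partial_tw=-i\nabla\cE-i\cD w+if''(Q)(\eta,w)+i(\cN_3+\cR+\tilde e\cdot Z).
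\]
We pair it with $\nabla\cE$. The first term disappears, and $\la\cL_\omega w,iZ_j\ra=0$. An integration by parts gives $|\la\nabla\cE,i\cD w\ra|\lesssim(|\dot\xi|+|e|)\rho^2$, and the dependence of $\cE$ on $\omega$ costs $O(|e|\rho^2)$. By \eqref{bounds}, \eqref{N3}, and $\rho\leq\theta$,
\[
\dot\cE=\la\cL_\omega w,if''(Q)(\eta,w)\ra+O(\theta^2\rho^2).
\]
We insert $w=z+r$. By Lemma \ref{smoothing} and the Cauchy--Schwarz inequality, the terms which contain $r$ have integral $O(\mu\bar\rho^2)$. In the remaining term, \eqref{bounds} allows us to replace $\eta$ by $\sum T_n^{-1/2}g_n$.

Diagonalize $-i\cL_0$ on the complexification of $\mathcal Z$. By \eqref{eqz}, the coordinates of $z$ satisfy $\dot z_j=i\ell_jz_j+O(\theta\rho)$, where each $|\ell_j|$ is one of the eigenvalues $\lambda_i$. For each $n$ we are left with finitely many integrals
\[
T_n^{-1/2}\int_{I\cap I_n}a(\bp)\,e^{\pm i\Phi_l}z_jz_{j'}\,dt,\qquad l\in\{1,2\},
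\]
where $a$ is a symbol supported in the support of $A_l$. By \eqref{nonres}, $|\pm E_l+\ell_j+\ell_{j'}|\geq C_n^{-1}$ there. One integration by parts bounds the sum of these integrals by
\[
C_nT_n^{-1/2}\bar\rho^2+C_nT_n^{-1/2}\int_{I\cap I_n}\theta\rho^2\leq2^{-n}\mu\bar\rho^2+\int_{I\cap I_n}\theta^2\rho^2,
\]
since $\Lambda_n\geq C_n$ and $T_n$ is large. We sum over $n$.
\end{proof}

\begin{prop}\label{selfmap}
If $\mu$ is small and $K$ is large, then for all $e\in\mathcal K$ and $T_*>t_0$ the solution to \eqref{forced} exists on $[t_0,T_*]$ and satisfies $\|w\|_{H^1}\leq\rho$. Moreover $\tilde e$, extended by zero after $T_*$, belongs to $\mathcal K$.
\end{prop}
\begin{proof}
Suppose that $\|w\|_{H^1}\leq\rho$ on $[t,T_*]$. Starting from $t$, cut this interval into pieces $I^0,I^1,\dots$ with $\int_{I^l}\theta^2=\mu^2$, the last one possibly shorter. Then $\sup_{I^l}\rho\leq e^{-l}\rho(t)$. Lemma \ref{energy} gives
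\[
\|w(t)\|_{H^1}^2\lesssim\cE(t)\lesssim\mu\sum_le^{-2l}\rho(t)^2 .
\]
We fix $\mu$ so that this implies $\|w(t)\|_{H^1}\leq\rho(t)/2$. The first claim follows by continuity.

For the second, we use $\frac12\frac d{dt}\|g\|_2^2=\la\cP(g),ig\ra$ for $g=Q+\eta+w$ and for $g=Q+\eta$, and we subtract. Since $\la Q,w\ra=0$ and $\la\tilde e\cdot Z,iQ\ra=\tilde e_1$,
\[
\frac d{dt}\Big(\la\eta,w\ra+\tfrac12\|w\|_2^2\Big)=-\tilde e_1+O(\theta^2\rho).
\]
Hence $|\int_t^{T_*}\tilde e_1|\lesssim\rho(t)$. Together with \eqref{N3}, this gives $\tilde e\in\mathcal K$ once $K$ exceeds the implicit constants.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Fix $T_*$. We claim that the map $e\mapsto\tilde e$ is continuous on $\mathcal K$ for the weak-$*$ topology, which is metrizable there. Let $e^l\rightharpoonup e$. The parameters $\omega,\xi,X,\gamma,b_\pm$ converge locally uniformly. The function $\Psi[e]$ depends on $e$ only through these parameters, each step of its construction is continuous in them, and the series $\sum H_n$ converges in $H^1$ uniformly in $e$. Hence $\Psi[e^l]\to\Psi[e]$ in $H^1$, locally uniformly in time.

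The functions $\psi^l=\Psi[e^l]+\cG^lw^l$ are bounded in $H^1$, and they solve
\[
i\partial_t\psi^l+\partial_x^2\psi^l+f(\psi^l)=\cG^l\big((e^l-\tilde e^l)\cdot Z\big),\qquad\psi^l(T_*)=\Psi[e^l](T_*).
\]
Along any subsequence for which $\tilde e^l$ converges weakly-$*$, the Duhamel integrals of the right-hand sides converge in $C([t_0,T_*];H^1)$. By Gronwall's lemma, so does $\psi^l$. The limit solves \eqref{forced} for $e$, and the claim follows from uniqueness.

By Proposition \ref{selfmap} and the Schauder--Tychonoff theorem, there is $e^{T_*}\in\mathcal K$ with $\tilde e=e$. The right-hand side of \eqref{forced} then vanishes. We obtain a solution $\psi^{T_*}$ to the NLS on $[t_0,T_*]$ such that $\|\psi^{T_*}-\Psi[e^{T_*}]\|_{H^1}\leq2\rho$.

Now let $T_*\to\infty$. Along a subsequence, $e^{T_*}\rightharpoonup e\in\mathcal K$. The solutions $\psi^{T_*}$ are bounded in $H^1$ and equi-Lipschitz in $H^{-1}$. So we may assume that they converge, weakly in $H^1$ at every time and locally uniformly in $(t,x)$. The limit $\psi$ solves the equation and is bounded in $H^1$, hence it is continuous in $H^1$ by the Duhamel formula. It satisfies
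\[
\|\psi(t)-\Psi[e](t)\|_{H^1}\leq2\rho(t)\leq2t^{-1/2}\qquad(t\geq t_0).
\]
We also have $\|e^{i\xi y}Q_\omega-Q_{\omega_0}\|_{H^1}\lesssim v_1+t_0^{-2\delta}$. The theorem follows from Proposition \ref{approx}, after a translation of time by $t_0$.\qed

\subsection{Proof of Theorem \ref{thm1}}
By Propositions \ref{A1} and \ref{A2} below, Theorem \ref{thm2} applies. We take $m$ small, and we use the symmetries to set $\gamma(0)=X(0)=0$. Then $\psi(0)$ is as close to $Q_\omega$ as we wish.

Suppose that \eqref{resolve} holds for some $\phi$, and let $D(t)=U(t)(\psi_+-\phi)+W(t)$. Adding to $\Omega_t$ a long interval centered at $X(t)$, we get $\limsup\|D(t)\|_{L^2(\R\setminus\Omega_t)}\leq2\varepsilon$. On the other hand $\|D(t)\|_{L^2(\Omega_t)}\to0$. For the free wave this follows from density and the dispersive estimate, and for $W$ from $\|W\|_\infty^2\leq2\|W\|_2\|\partial_xW\|_2\to0$. As $\varepsilon$ is arbitrary, $D(t)\to0$ in $L^2$. Thus $U(-t)W(t)$ converges in $L^2$. Since its derivative tends to zero, the limit is zero. This contradicts $m_\infty>0$.\qed

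\appendix
\section{}

Hypothesis (H1) is clear for both models. For \eqref{pure}, $\sm(\omega)$ is a multiple of $\omega^{\frac2{p-1}-\frac12}$, so (H2) holds if $p\neq5$. The absence of resonances for $p>5$ is part of the analysis in \cite{KS}. We give a short proof for all $p>3$. It is based on an identity of Chang, Gustafson, Nakanishi, and Tsai \cite{CGNT}, used as in \cite{Martel}.

\begin{prop}\label{A1}
For \eqref{pure} with $p>3$, hypothesis \textup{(H3)} holds for every $\omega_0>0$.
\end{prop}
\begin{proof}
Let $s=2/(p-1)\in(0,1)$. By scaling we take $\omega_0=s^2$, so that $Q^{p-1}=s(s+1)\sech^2y$. Set $S=\partial_y+s\tanh y$, and
\[
L_2=-\partial_y^2+s^2+c_2\sech^2y,\qquad L_3=-\partial_y^2+s^2-c_3\sech^2y,
\]
where $c_2=s(1-s)$ and $c_3=(1-s)(2-s)$. Note that $0<c_2<c_3<2$. A direct computation gives $L_-=S^*S$, $L_2=SS^*$, and $SL_+S^*=S^*L_3S$. Hence $S^2L_+L_-=L_2L_3S^2$.

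Let $(a_0,b_0)$ be a real bounded solution to the system in (H3). Then $a=S^2b_0$ and $b=s^{-2}L_3a$ are bounded, and $L_3a=s^2b$, $L_2b=s^2a$. It follows that $a-b$, $a'$, and $b'$ decay exponentially. Consider the quadratic form
\[
\mathcal Q(a,b)=\int a'^2+b'^2+s^2(a-b)^2+(c_2b^2-c_3a^2)\sech^2y .
\]
By the equations, $(a,b)$ is $\mathcal Q$-orthogonal to itself and to $(1,1)$. For $\tilde a=a-a(0)$ and $\tilde b=b-a(0)$, we get
\[
\mathcal Q(\tilde a,\tilde b)=a(0)^2\mathcal Q(1,1)=2(c_2-c_3)a(0)^2\leq0 .
\]
The function $\tanh y$ solves $u''+2\sech^2y\,u=0$ and vanishes only at $0$. Since $\tilde a(0)=0$, this implies $\int\tilde a'^2\geq2\int\tilde a^2\sech^2y$. Therefore
\[
\mathcal Q(\tilde a,\tilde b)\geq\int\big((2-c_3)\tilde a^2+c_2\tilde b^2\big)\sech^2y .
\]
So $\tilde a=0$ and $a(0)=0$, that is, $S^2b_0=0$. Then $b_0$ is a combination of $Q$ and $yQ$, whence $s^4b_0=L_+L_-b_0=0$ and $a_0=0$.
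\end{proof}

\begin{prop}\label{A2}
For \eqref{comb} with $4<q<p<5$, hypotheses \textup{(H2)} and \textup{(H3)} hold for all $\omega_0$ outside a bounded discrete subset of $(0,\infty)$. For large $\omega_0$ we have $\sm'(\omega_0)>0$.
\end{prop}
\begin{proof}
Write $Q_\omega(x)=\omega^{\frac1{p-1}}u_\alpha(\sqrt\omega x)$ with $\alpha=\omega^{-\frac{p-q}{p-1}}$. Then
\[
u_\alpha=(1-\partial_y^2)^{-1}(u_\alpha^p-\alpha u_\alpha^q).
\]
This equation has a unique positive even decaying solution for each $\alpha\geq0$, and $e^{|y|}u_\alpha$ is bounded above and below. The right-hand side is therefore analytic near $u_\alpha$, in the space of even continuous functions with norm $\|e^{|y|}u\|_\infty$. Its differential is compact, and $L_+$ has no even kernel. By the implicit function theorem, $u_\alpha$ is analytic in $\alpha\in[0,\infty)$.

Hence $\sm(\omega)=\frac12\omega^{\frac2{p-1}-\frac12}\|u_\alpha\|_2^2$ is analytic, and $\sm'>0$ for large $\omega$. This settles (H2).

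Consider now the rescaled system in (H3). Its potentials decay exponentially. So its solutions which are bounded at $+\infty$ form a plane, with a basis depending analytically on $\alpha$ near any given value. The same holds at $-\infty$. A resonance occurs exactly when the determinant of these four solutions vanishes. By Proposition \ref{A1}, this does not happen at $\alpha=0$. The resonant values of $\alpha$ have therefore no accumulation point in $[0,\infty)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFG} J. Bellazzini, L. Forcella, and V. Georgiev. NLS with mass-subcritical combined nonlinearities: small mass $L^2$-scattering. arXiv:2511.04340.

\bibitem{BL83} H. Berestycki and P.-L. Lions. Nonlinear scalar field equations. I. \emph{Arch. Ration. Mech. Anal.}, 82:313--345, 1983.

\bibitem{BJM} M. Borghese, R. Jenkins, and K. McLaughlin. Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation. \emph{Ann. Inst. H. Poincar\'e C}, 35:887--920, 2018.

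\bibitem{BP} V. Buslaev and G. Perelman. Scattering for the nonlinear Schr\"odinger equation: states close to a soliton. \emph{St. Petersburg Math. J.}, 4:1111--1142, 1993.

\bibitem{BS} V. Buslaev and C. Sulem. On asymptotic stability of solitary waves for nonlinear Schr\"odinger equations. \emph{Ann. Inst. H. Poincar\'e C}, 20:419--475, 2003.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai. Spectra of linearized operators for NLS solitary waves. \emph{SIAM J. Math. Anal.}, 39:1070--1111, 2007.

\bibitem{CHS5} X. Chen, J. Holmer, and S. Shen. Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation. arXiv:2611.17243.

\bibitem{CHS3} X. Chen, J. Holmer, and S. Shen. A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation. arXiv:2611.17291.

\bibitem{CG} C. Collot and P. Germain. Asymptotic stability of solitary waves for one dimensional nonlinear Schr\"odinger equations. arXiv:2306.03668.

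\bibitem{Cu1} S. Cuccagna. A revision of ``On asymptotic stability in energy space of ground states of NLS in 1D''. arXiv:0711.4192.

\bibitem{Cu3} S. Cuccagna. On asymptotic stability of moving ground states of the nonlinear Schr\"odinger equation. \emph{Trans. Amer. Math. Soc.}, 366:2827--2888, 2014.

\bibitem{CM} S. Cuccagna and M. Maeda. The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$. arXiv:2404.14287.

\bibitem{Germain} P. Germain. A review on asymptotic stability of solitary waves in nonlinear dispersive problems in dimension one. arXiv:2410.04508.

\bibitem{Grillakis} M. Grillakis. Linearized instability for nonlinear Schr\"odinger and Klein--Gordon equations. \emph{Comm. Pure Appl. Math.}, 41:747--774, 1988.

\bibitem{KMM} M. Kowalczyk, Y. Martel, and C. Mu\~noz. Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes. \emph{J. Eur. Math. Soc.}, 24:2133--2167, 2022.

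\bibitem{KS} J. Krieger and W. Schlag. Stable manifolds for all monic supercritical focusing nonlinear Schr\"odinger equations in one dimension. \emph{J. Amer. Math. Soc.}, 19:815--920, 2006.

\bibitem{LS} B. Liu and A. Soffer. The large time asymptotics of nonlinear multichannel Schr\"odinger equations. arXiv:2501.07732.

\bibitem{Martel} Y. Martel. Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode. \emph{Probab. Math. Phys.}, 3:839--867, 2022.

\bibitem{MM} Y. Martel and F. Merle. Multi solitary waves for nonlinear Schr\"odinger equations. \emph{Ann. Inst. H. Poincar\'e C}, 23:849--864, 2006.

\bibitem{Soffer} A. Soffer. Soliton dynamics and scattering. In \emph{International Congress of Mathematicians, Vol. III}, pages 459--471. Eur. Math. Soc., 2006.

\bibitem{SS1} A. Soffer and G. Stewart. Scattering and localized states for defocusing nonlinear Schr\"odinger equations with potential. arXiv:2402.11366.

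\bibitem{SS2} G. Stewart and A. Soffer. Weakly localized states of one dimensional Schr\"odinger equations have localized energy. arXiv:2510.16283.

\bibitem{Tao} T. Tao. A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations. \emph{Dyn. Partial Differ. Equ.}, 4:1--53, 2007.

\bibitem{Weinstein} M. I. Weinstein. Modulational stability of ground states of nonlinear Schr\"odinger equations. \emph{SIAM J. Math. Anal.}, 16:472--491, 1985.

\bibitem{Yafaev} D. R. Yafaev. On the violation of unitarity in time-dependent potential scattering. \emph{Soviet Math. Dokl.}, 19:1517--1521, 1978.

\end{thebibliography}

\end{document}
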